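\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Gap}{Gap}
\DeclareMathOperator{\supp}{supp}
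\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Canonical currents with gaps]{The set of canonical currents with gaps on a projective K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a projective K3 surface has an automorphism of positive entropy and an elliptic fibration with infinite automorphism group. We prove that it carries closed positive currents which are unique in their cohomology classes and are not fully supported, and that these classes form a set of rays of Hausdorff dimension at least $1/6$. This applies to every $(2,2,2)$-surface of Picard rank $3$, and to every projective K3 surface of Picard rank at least $6$ with an automorphism of positive entropy. On $(2,2,2)$-surfaces of Picard rank $3$ the set of rays always has measure zero, and its dimension can equal $1$.
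\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3 surface of Picard rank $\rho$. The group $\Aut(X)$ acts on the hyperbolic space $\bH\subset\NS_\bR(X)$, and its limit set consists of rays of nef classes with self-intersection zero. Such a class often contains only one closed positive current. Cantat \cite{Can} proved this for the eigenclasses of an automorphism of positive entropy. When $\rho\ge3$ and $X$ has no $(-2)$-curves, the limit set is all of $\partial\bH$ and uniqueness holds on every irrational ray. The resulting currents are the \emph{canonical currents} of Filip--Tosatti \cite[Thm.~1 and \S1.1]{FT1}.

For $\Gamma\subset\Aut(X)$, let $\Gap(\Gamma)$ be the set of rays in the limit set of $\Gamma$ whose classes $f$ contain exactly one closed positive current $\eta_f$, and for which $\supp\eta_f\ne X$. Put $\Gap(X):=\Gap(\Aut(X))$. Dimensions and measures on $\partial\bH$ refer to a visual metric.

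The first rigid currents with gaps came from McMullen's Siegel disks on nonprojective K3 surfaces \cite{McM}. In the projective case, Filip--Tosatti \cite{FT2} considered \emph{strict} $(2,2,2)$-surfaces, meaning smooth surfaces of that degree in $(\bP^1)^3$ with $\rho=3$. They showed that $\Gap(X)$ contains an uncountable dense $F_\sigma$ set when $X$ is close to a certain singular surface. More recently Cao \cite{Cao} found projective K3 surfaces with $\rho\ge4$, also close to singular ones, on which an automorphism of positive entropy has Herman rings. Its eigencurrents and its measure of maximal entropy then have gaps.

These results concern specially constructed surfaces. We show that no construction is needed, and that the set of rays is much more than uncountable.

\begin{theoremintro}[Gaps on every surface]\label{thm:main}
Let $X$ be a projective K3 surface with an automorphism of positive entropy and an elliptic fibration with infinite automorphism group. Then $\Gap(X)$ contains an $F_\sigma$ set which is dense in the limit set and has Hausdorff dimension at least $1/6$. In particular this holds
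\begin{enumerate}
\item[(i)] for every strict $(2,2,2)$-surface, and more generally for every elliptic projective K3 surface with $\rho\ge3$ and no $(-2)$-curves;
\item[(ii)] for every projective K3 surface with $\rho\ge6$ that has an automorphism of positive entropy.
\end{enumerate}
\end{theoremintro}

\noindent Elliptic fibrations are not required to have a section. Theorem~\ref{thm:dichotomy} gives a version for subgroups, in which Kummer groups are the only exception.

At the end of \cite[\S2.3]{FT2} it is asked whether the currents of Liouvillian rays, whose geodesics make very long cusp excursions, are fully supported. They are, and much shorter excursions suffice.

\begin{theoremintro}[Full support along unbounded geodesics]\label{thm:full}
Suppose that $\rho\ge3$ and that $X$ has no $(-2)$-curves. Let $f\in\partial\bH$ be irrational. If a geodesic ray ending at $f$ is unbounded in $\Aut(X)\backslash\bH$, then $\supp\eta_f=X$. Consequently, if $X$ is elliptic then $\Gap(X)$ has Lebesgue measure zero.
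\end{theoremintro}

On a strict $(2,2,2)$-surface, $\Gap(X)$ is therefore always a null subset of the circle of dimension at least $1/6$. No smaller universal upper bound than $1$ holds for its dimension, as the first part of the next theorem shows. The second part strengthens \cite[Thm.~2]{FT2}. We write $\Vol$ for the invariant probability measure defined by the holomorphic $2$-form.

\begin{theoremintro}[Full dimension and small supports]\label{thm:examples}\leavevmode
\begin{enumerate}
\item[(i)] There is a strict $(2,2,2)$-surface for which $\Gap(X)$ has Hausdorff dimension $1$.
\item[(ii)] For each $\ve>0$ there is a nonempty open set of real $(2,2,2)$-surfaces whose strict members $X$ have the following property. There are an open set $W\supset X(\bR)\neq\emptyset$ with $\Vol(W)>1-\ve$, and a compact set $F\subset\Gap(X)$ of dimension greater than $1-\ve$, such that $\eta_f$ vanishes on $W$ for all $f\in F$.
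\end{enumerate}
\end{theoremintro}

As in \cite{FT2}, which follows Ghys \cite{Ghys} and Rebelo--Roeder \cite{RR}, the gaps come from automorphisms that are close to the identity on an open set. There are two differences. We find such automorphisms near the tangencies between two elliptic fibrations, with no degeneration of the surface. We also replace iterated commutators by a pigeonhole argument which retains almost all of the entropy of a random walk. Betti coordinates, tangencies between fibrations and Kummer groups are used throughout the work of Cantat--Dujardin \cite{CD1,CD2}, and we borrow that framework.

Some questions remain. We do not know whether $1/6$ is optimal. Theorem~\ref{thm:main} does not cover surfaces without parabolic automorphisms; if $\Aut(X)$ is infinite, these have $\rho\le5$. Finally, our rays are not prescribed in advance, so we say nothing about the eigencurrents of a single automorphism, which are the subject of \cite{Cao}.

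\section{Existence of gaps}

\subsection*{Outline}
In \S\ref{ssec:pigeon} we show that maps close to the identity have exponentially many compositions that are closer still. In \S\ref{ssec:slow} this becomes a lower bound for the dimension of $\Gap(X)$. We apply the bound to two tangent elliptic fibrations in \S\ref{ssec:tangent}, and show in \S\ref{ssec:kummer} that such fibrations exist. The letter $C$ denotes constants that may change from line to line.

\subsection{Pigeonhole estimates}\label{ssec:pigeon}

\subsubsection{Setup}
Let $K\subset\bC^d$ be compact and let $K_r$ be its open $r$-neighborhood. Let $S$ be a finite set with an involution $s\mapsto\bar s$. A \emph{$\delta$-small system} is a family of holomorphic maps $\phi_s\colon K_1\to\bC^d$ such that $|\phi_s-\id|\le\delta$, and $\phi_{\bar s}(\phi_s(z))=z$ whenever $z$ and $\phi_s(z)$ lie in $K_1$.

For a word $w=s_1\cdots s_N$ put $\bar w=\bar s_N\cdots\bar s_1$ and $\phi_w=\phi_{s_N}\circ\cdots\circ\phi_{s_1}$. We say that $\phi_w$ is defined at $z$ if $z$ and all its successive images lie in $K_1$. In that case $\phi_{\bar w}(\phi_w(z))=z$.

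\begin{proposition}[Many words near the identity]\label{prop:words}
Given $K$ and $\alpha>0$, there are $\delta=\delta(K,\alpha)>0$ and an integer $L\geq1$, both independent of $S$, with the following property. For every $\delta$-small system and every $n\ge0$ there is a set $W_n$ of words of length $L_n:=2^nL$ such that
\[
\#W_n\ge e^{-\alpha L_n}(\#S)^{L_n},
\]
and such that for $w\in W_n$ the map $\phi_w$ is defined on $K_{1/2}$ and satisfies $|\phi_w-\id|\le2^{-n}/100$ there.
\end{proposition}

\begin{proof}
Put $\ve_n=2^{-n}/100$, $r_n=\frac12+\frac1{n+4}$ and $m_n=r_n-r_{n+1}$. Then $m_n\ge2\ve_n$.

We first recall the standard entropy bound for analytic functions \cite{KT}. The holomorphic maps $K_{r_n}\to\bC^d$ bounded by $1$ can be divided into $M_n$ classes, where
\[
\log M_n\le C(n+1)^{5d+1},\qquad C=C(K),
\]
so that two maps in one class differ by at most $\ve_{n+1}/2$ on $K_{r_{n+1}}$. To see this, cover $K_{r_{n+1}}$ by $O(m_n^{-2d})$ polydiscs whose doubles lie in $K_{r_n}$. On each of them, a map is determined to the required precision by its $O((n+1)^d)$ normalized Taylor coefficients of degree $O(n+1)$, each known to $O(n+1)$ binary digits.

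Choose $L$ with $\sum_n2^{-n}\log M_n\le\alpha L$, and put $\delta=\ve_0/L$. We construct sets $W_n$, invariant under $w\mapsto\bar w$, such that $\phi_w$ is defined on $K_{r_n}$ and $|\phi_w-\id|\le\ve_n$ there. We start with $W_0=S^L$. Given $W_n$, choose $W'\subset W_n$ with $\#W'\ge\#W_n/M_n$ such that the maps $\phi_w-\id$, $w\in W'$, lie in one class. Put
\[
W_{n+1}:=\{u\bar v: u,v\in W'\}.
\]
This set is invariant under $w\mapsto\bar w$. Let $z\in K_{r_{n+1}}$. Both $\phi_u(z)$ and $\phi_v(z)$ lie in the closed ball of radius $\ve_n$ about $z$. On this ball the Cauchy estimate gives $\|D\phi_{\bar v}-\id\|\le\ve_n/(m_n-\ve_n)\le1$. Hence
\[
|\phi_{u\bar v}(z)-z|=|\phi_{\bar v}(\phi_u(z))-\phi_{\bar v}(\phi_v(z))|\le2|\phi_u(z)-\phi_v(z)|\le\ve_{n+1}.
\]
Finally, let $a_n=\log\#S-L_n^{-1}\log\#W_n$. Words are not reduced, so $\#W_{n+1}=(\#W')^2$. Thus $a_0=0$ and $a_{n+1}\le a_n+L_n^{-1}\log M_n$, which gives $a_n\le\alpha$.
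\end{proof}

\subsection{Currents from slow automorphisms}\label{ssec:slow}

\subsubsection{Setup}
Fix a K\"ahler form $\omega_0$ whose class $o$ lies in $\bH$, and put $|\gamma|=d(o,\gamma^*o)$ for $\gamma\in\Aut(X)$. The action on $\bH$ is discrete with finite kernel. Hence any ball of radius $R$ contains $\gamma^*o$ for at most $Ce^{\rho R}$ elements $\gamma$.

Let $\Theta_1,\Theta_2$ be closed positive currents in the same class $f$. Write $\Theta_1-\Theta_2=dd^cu$ with $\int u\,d\!\Vol=0$. Green's formula for the Laplacian of $\omega_0$ gives
\begin{equation}\label{eq:green}
\|u\|_{L^1(\Vol)}\le C\,(f\cdot o).
\end{equation}
The next lemma is the argument of Sibony--Verbitsky presented in \cite{FT1}.

\begin{lemma}[Uniqueness]\label{lem:unique}
If $\inf_{\gamma\in\Aut(X)}f\cdot\gamma^*o=0$, then $f$ contains at most one closed positive current.
\end{lemma}

\begin{proof}
Apply \eqref{eq:green} to $\gamma_*\Theta_1$ and $\gamma_*\Theta_2$. Since $\Vol$ is invariant, $\|u\|_{L^1}=\|u\circ\gamma^{-1}\|_{L^1}\le C(f\cdot\gamma^*o)$ for all $\gamma$. So $u=0$.
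\end{proof}

\begin{definition}[Slow sets]
Let $V\subset X$ be open, and identified by a holomorphic embedding with a closed submanifold of $K_1\subset\bC^d$ that meets $K_{1/4}$. A finite symmetric set $S\subset\Aut(X)$ is \emph{$\delta$-slow on $V$} if there is a $\delta$-small system indexed by $S$, with $\bar s=s^{-1}$, such that $s(x)=\phi_s(x)$ whenever $x\in V$ and $\phi_s(x)\in K_1$.
\end{definition}

For example, suppose that all elements of $S$ fix a point $x$, and that their derivatives are within $\delta/2$ of the identity in some basis of $T_xX$. After rescaling a chart at $x$, the set $S$ is $\delta$-slow with $K=\{0\}\subset\bC^2$.

\begin{theorem}[Dimension estimate]\label{thm:dimension}
Let $S$ be $\delta(K,\alpha)$-slow on $V$, and let $\mu$ be the uniform probability measure on $S$. Suppose that for some $T>0$ and $\kappa>4\alpha$:
\begin{enumerate}
\item[(a)] $|s_N\cdots s_1|\le TN+C$ for all $N$ and all $s_i\in S$;
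\item[(b)] convolution by $\mu$ has norm at most $e^{-\kappa/2}$ on $\ell^2(\langle S\rangle)$.
\end{enumerate}
Then there is a compact set $F\subset\Gap(\langle S\rangle)$ of Hausdorff dimension at least $(\kappa-4\alpha)/T$ such that $\eta_f$ vanishes on $V\cap K_{1/4}$ for all $f\in F$.
\end{theorem}

\begin{proof}
\emph{Step 1: a random sequence.} Form an infinite word $s_1s_2\cdots$ by concatenating independent, uniformly chosen blocks: one from $W_0$, two from $W_1$, three from $W_2$, and so on. Let $N_j$ be the total length of the first $j$ blocks, and put $\gamma_j=s_{N_j}\cdots s_1$ and $x_j=\gamma_j^*o$, with $x_0=o$. Since the number of blocks of each length tends to infinity, $N_{j+1}-N_j=o(N_j)$. By (a),
\[
d(x_j,x_{j+1})\le\ell_j:=T(N_{j+1}-N_j)+C=o(N_j).
\]
We have $\sum_n(n+1)2^{-n}/100<1/4$. So on $V\cap K_{1/4}$ each $\gamma_j$ is the restriction of a holomorphic map $K_{1/4}\to K_{1/2}$. As $V\cap K_{1/2}$ is relatively compact in $V$, the Cauchy estimates show that
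\begin{equation}\label{eq:bounded}
\text{the forms }\gamma_j^*\omega_0\text{ are locally uniformly bounded on }V\cap K_{1/4}.
\end{equation}

\emph{Step 2: the sequence is spread out.} By Proposition~\ref{prop:words}, the law of $\gamma_j$ is at most $e^{\alpha N_j}\mu^{*N_j}$. By (b), $\sum_\gamma\mu^{*N}(\gamma)^2\le e^{-\kappa N}$. So the elements with $\mu^{*N}(\gamma)>e^{-(\kappa-2\alpha)N}$ have total $\mu^{*N}$-mass at most $e^{-2\alpha N}$. The probability that $\gamma_j$ is such an element, for $N=N_j$, is therefore at most $e^{-\alpha N_j}$. This is summable. Hence there are $j_0$ and an event $\cE$ of positive probability on which this never happens for $j\ge j_0$. For $j\ge j_0$ and any ball $B(p,R)\subset\bH$ we obtain
\begin{equation}\label{eq:spread}
\Prob\big(\cE\text{ and }x_j\in B(p,R)\big)\le Ce^{\rho R-(\kappa-3\alpha)N_j}.
\end{equation}
Take $p=o$ and $R=cN_j$ with $c=\alpha/2\rho$. By Borel--Cantelli, almost surely on $\cE$ we have $|\gamma_j|\ge cN_j$ for all large $j$.

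A geodesic segment at distance at least $R$ from a point subtends an angle at most $Ce^{-R}$ there. Applied at $o$, this shows that $x_j$ converges to some $\xi\in\partial\bH$, almost surely on $\cE$. By Lusin's theorem we may shrink $\cE$ to a compact set of positive probability on which all of this holds and $\xi$ is continuous. Put $F=\xi(\cE)$.

\emph{Step 3: dimension.} Put $R_j=\ell_j+2\log(j+1)+C_1=o(N_j)$, with $C_1$ a large constant. We claim that
\begin{equation}\label{eq:shadow}
\text{every point $p\neq o$ of the ray $[o,\xi)$ satisfies $d(p,x_j)\le R_j$ for some $j$.}
\end{equation}
If not, each segment $[x_j,x_{j+1}]$ subtends at $p$ an angle at most $Ce^{-C_1}(j+1)^{-2}$. These angles add up to less than $\pi$. This is impossible, since $o$ and $\xi$ lie in opposite directions from $p$.

Let $D\subset\partial\bH$ be the ball of angular radius $e^{-t}$ about $\xi_0$, and let $p$ be the point of $[o,\xi_0)$ at distance $t$ from $o$. If $\xi\in D$, then $[o,\xi)$ passes within distance $1$ of $p$. So $x_j\in B(p,R_j+1)$ for some $j$. For this $j$ we have $t\le TN_j+R_j+C$, hence $N_j\ge(1-o(1))t/T$ as $t\to\infty$. Summing \eqref{eq:spread} over these $j$ gives, for large $t$ and uniformly in $\xi_0$,
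\[
\Prob(\cE\text{ and }\xi\in D)\le e^{-(\kappa-4\alpha)t/T}.
\]
The mass distribution principle now gives the bound for the dimension of $F$.

\emph{Step 4: the currents.} Let $f$ be the class on the ray $\xi$ with $f\cdot o=1$. Any weak limit of $\gamma_j^*\omega_0/(x_j\cdot o)$ is a closed positive current in $f$. Since $x_j\cdot o\to\infty$, it vanishes on $V\cap K_{1/4}$ by \eqref{eq:bounded}.

For uniqueness, apply \eqref{eq:shadow} to the point $p$ at distance $t$ from $o$, and let $t\to\infty$. Then $j\to\infty$ and $cN_j\le t+R_j$, so $R_j=o(t)$. The function $x\mapsto\log(f\cdot x)$ is $1$-Lipschitz on $\bH$ and equals $-t$ at $p$. So $f\cdot x_j\le e^{R_j-t}\to0$, and Lemma~\ref{lem:unique} applies.
\end{proof}

\subsection{Tangent elliptic fibrations}\label{ssec:tangent}

\subsubsection{Setup}
We recall some standard facts, see \cite{CD2} and \cite{Nik2}. For an elliptic fibration $\pi\colon X\to\bP^1$, let $M_\pi$ be the group of automorphisms acting on each smooth fiber by a translation. It is a finitely generated abelian group, of finite index in the group of automorphisms of the fibration. Its elements $g$ of infinite order are parabolic, and $|g^n|\le2\log|n|+C$ for $n\neq0$. Every parabolic automorphism has a power in some $M_\pi$.

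Let $B^\circ$ be the set of regular values of $\pi$, let $X^\circ=\pi^{-1}(B^\circ)$, and let $\cL$ be the local system $H_1(\pi^{-1}(t),\bZ)$ on $B^\circ$. Over a disc in $B^\circ$, a local section and a basis $\varpi_1,\varpi_2$ of periods give real-analytic \emph{Betti coordinates} $(t,v)$ with $v\in\bR^2/\bZ^2$. In these coordinates $g\in M_\pi$ acts by
\begin{equation}\label{eq:betti}
g(t,v)=(t,v+b_g(t)).
\end{equation}
The local maps $b_g$ are defined up to sections of $\cL$. They determine a class $c(g)\in H^1(B^\circ,\cL)$, and a real-analytic $\cL_\bR$-valued $1$-form $db_g$ which represents $c(g)$ over $\bR$. Both are additive in $g$. A smooth fiber on which $b_g\in\bQ^2$ is called a \emph{torsion fiber}. It is fixed pointwise by a power of $g$.

\begin{lemma}[Twisting]\label{lem:twist}\leavevmode
\begin{enumerate}
\item[(i)] If $g\in M_\pi$ has infinite order, then $b_g$ is a local diffeomorphism on a dense open subset of $B^\circ$. In particular the torsion fibers are dense.
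\item[(ii)] Any sequence of distinct elements $g_n\in M_\pi$ has a subsequence along which $\|Dg_n\|\to\infty$ almost everywhere on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that if $c(g)$ is torsion, then $g$ has finite order. Passing to a power, we may assume that $c(g)=0$ and that $g$ preserves each component of each singular fiber. Then $b_g$ can be chosen globally, so $g$ is isotopic to the identity on $X^\circ$. Hence $g^*o=o+D$, where $D$ is a combination of components of singular fibers. Since $g^*D=D$, the classes $(g^k)^*o=o+kD$ all have square $1$. Thus $D^2=o\cdot D=0$, and $D=0$ by the Hodge index theorem. So $g$ fixes a K\"ahler class and has finite order.

It follows that $c$ is injective on $M_\pi\otimes\bQ$, and therefore on $M_\pi\otimes\bR$. For $0\ne P\in M_\pi\otimes\bR$, the real-analytic form $db_P$ thus vanishes only on a closed set of measure zero.

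Write $b_g=(b_1,b_2)$. As $b_1\varpi_1+b_2\varpi_2$ is holomorphic, the form $\varpi_1db_1+\varpi_2db_2$ has type $(1,0)$. So at each point $db_g$ is zero or invertible, which proves (i). For (ii), fix a norm on $M_\pi\otimes\bR$ and pass to a subsequence with $g_n/\|g_n\|\to P\neq0$. Then $db_{g_n}/\|g_n\|\to db_P$, and we conclude by \eqref{eq:betti}.
\end{proof}

Call two distinct elliptic fibrations \emph{tangent} if their fibers are tangent along an irreducible curve that dominates both bases.

\begin{proposition}[Tangencies produce gaps]\label{prop:tangent}
Let $\pi,\pi'$ be tangent, and let $g\in M_\pi$ and $g'\in M_{\pi'}$ have infinite order. Then $\Gap(\langle g,g'\rangle)$ contains a countable union of compact sets which has Hausdorff dimension at least $1/6$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:twist}(i), the curve of tangency has a point $x_0$ with the following properties. The fiber $E$ of $\pi$ through $x_0$ is a torsion fiber for $g$, the value $t_0=\pi'(x_0)$ is regular, and $b_{g'}$ is a local diffeomorphism at $t_0$. Replacing $g,g'$ by powers, we may assume that $g$ fixes $E$ pointwise. Since $g,g'$ are parabolic with distinct fixed points, by ping-pong we may also assume that they freely generate a free group.

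Let $Q$ be a large integer. Constants below do not depend on $Q$. By Dirichlet's theorem there are $1\le n\le Q^2$ and $v\in\bZ^2$ with $|nb_{g'}(t_0)-v|\le C/Q$. Hence there is a point $t$ with
\[
b_{g'}(t)=v/n,\qquad|t-t_0|\le C/(nQ).
\]
The automorphism $(g')^n$ fixes the fiber of $\pi'$ over $t$ pointwise.

The map $\pi'|_E$ is critical at $x_0$, so in local coordinates it reads $\zeta\mapsto t_0+\zeta^m$ with $m\ge2$. Let $x\in E$ be a point with $\zeta^m=t-t_0$. It is fixed by $g$ and by $(g')^n$. The angle $\theta$ between the two fibers at $x$ satisfies
\[
\theta^2\le C|\zeta|^{2m-2}\le C|\zeta|^m\le C/(nQ).
\]
Let $A=Dg(x)$ and $B=D(g')^n(x)$. By \eqref{eq:betti},
\[
A=\id+u\otimes d\pi,\qquad B=\id+n\,u'\otimes d\pi',
\]
where $u,u'$ are vectors of bounded length, tangent to the fibers of $\pi,\pi'$ respectively. Therefore $\tau:=\tr\big((A-\id)(B-\id)\big)$ satisfies
\[
|\tau|=n\,|d\pi(u')|\,|d\pi'(u)|\le Cn\theta^2\le C_2/Q.
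\]

Let $\delta=\delta(\{0\},1)$ for $d=2$, and fix $\beta>0$ with $(1+\beta)^3-1\le\delta/2$. Put $k=\lfloor\beta^2Q/C_2\rfloor$. If $\tau\ne0$, there is a basis of $T_xX$ in which
\[
A=\begin{pmatrix}1&\tau/\beta\\0&1\end{pmatrix},\qquad B=\begin{pmatrix}1&0\\\beta&1\end{pmatrix}.
\]
If $\tau=0$, then $A$ and $B$ have a common fixed vector, and are arbitrarily close to the identity in a suitable basis. In both cases there is a basis in which $B^{\pm1}$ and all $A^a$ with $|a|\le k$ are within $\beta$ of the identity. So the set
\[
S=\{g^a(g')^{\pm n}g^{-a}:1\le a\le k\}
\]
is $\delta$-slow on a neighborhood of $x$.

This set consists of a basis of a free group of rank $k$ together with the inverses. By Kesten's theorem \cite{Kes}, the convolution operator has norm $\sqrt{2k-1}/k$. So condition (b) of Theorem~\ref{thm:dimension} holds with $\kappa=\log(k/2)=\log Q-O(1)$. A product of $N$ elements of $S$ has the form
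\[
g^{a_0}(g')^{\pm n}g^{a_1}\cdots(g')^{\pm n}g^{a_N},\qquad|a_i|\le k.
\]
So condition (a) holds with $T=2\log k+2\log n+O(1)\le6\log Q+O(1)$, and with an additive constant depending on $Q$. Theorem~\ref{thm:dimension}, with $\alpha=1$, gives a compact subset of $\Gap(\langle g,g'\rangle)$ of dimension at least $1/6-O(1/\log Q)$. Take the union over $Q$.
\end{proof}

\subsection{Kummer groups}\label{ssec:kummer}

\subsubsection{Setup}
In this paper we call $\Gamma\subset\Aut(X)$ a \emph{Kummer group} if $X$ is the minimal resolution of $A/\{\pm1\}$, for an abelian surface $A$, and every element of $\Gamma$ is induced by an affine automorphism of $A$. See \cite{CD1} for the general notion.

\begin{theorem}[Gaps or Kummer]\label{thm:dichotomy}
Let $\Gamma\subset\Aut(X)$ be non-elementary and contain a parabolic element. If $\Gamma$ is a Kummer group, then $\Gap(\Gamma)$ is empty. Otherwise $\Gap(\Gamma)$ contains an $F_\sigma$ set of Hausdorff dimension at least $1/6$ which is dense in the limit set of $\Gamma$.
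\end{theorem}

\begin{proof}
For a Kummer group, each limit ray is a limit of rescaled pullbacks of a flat polarization of $A$. It is thus represented by a current that descends from a nonzero constant semipositive form on $A$. This current has full support.

In general, let $\cP$ be the set of fibrations $\pi$ for which $\Gamma\cap M_\pi$ is infinite. It is $\Gamma$-invariant and infinite. If two members of $\cP$ are tangent, take the $\Gamma$-orbit of the set given by Proposition~\ref{prop:tangent}. It is dense because $\Gamma$ acts minimally on its limit set. So assume that no two members of $\cP$ are tangent. We show that $\Gamma$ is a Kummer group.

Each fibration defines a foliation with isolated singularities. For distinct $\pi,\pi'\in\cP$ we have:
\begin{equation}\label{eq:vertical}
\text{any curve along which the two foliations are tangent lies in a fiber of $\pi$.}
\end{equation}
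Indeed, by assumption such a curve lies in a fiber of $\pi$ or of $\pi'$. It is then a leaf of one foliation, hence of both.

So the foliation of $\pi'$ is transverse to all fibers of $\pi$ over a cofinite set $B_1\subset B^\circ$, and defines a flat holomorphic connection there. Its holonomy group $G$ acts on a fiber $E$ and preserves the nonconstant function $\pi'|_E$. Hence $G$ is finite, and $\pi^{-1}(B_1)=(\widetilde B\times E)/G$ for a Galois cover $\widetilde B\to B_1$. For general $e\in E$, the curve $\widetilde B\times\{e\}$ embeds as a cofinite subset of a smooth fiber of $\pi'$. So $\widetilde B$ compactifies to a curve $E'$ of genus one. The identification is algebraic, since the leaves are. Thus $X$ is birational to $A/G$ with $A=E'\times E$, and $\pi,\pi'$ lift to the vertical and horizontal foliations.

The holomorphic $2$-form of $X$ pulls back to a nonzero $G$-invariant holomorphic form on $A$. So the linear parts of $G$ have determinant $1$. Hence $A\to A/G$ is \'etale outside a finite set, and $X$ is the minimal resolution of $A/G$.

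Let $\pi''$ be any other member of $\cP$. The slope of its lifted foliation is a meromorphic function on $A$, not identically $0$ or $\infty$. By \eqref{eq:vertical}, its poles are vertical curves and its zeros are horizontal curves. These two classes are independent in homology, so the slope is constant. Thus every member of $\cP$ lifts to a linear foliation. The group $G$ preserves each of them, so its linear parts are scalar, hence $\pm1$. After dividing $A$ by the translations in $G$ and choosing an origin, we have $G=\{\pm1\}$.

Let $\gamma\in\Gamma$, and lift it near a general point to a local biholomorphism of the universal cover $\bC^2$. The lift takes three linear foliations to three linear foliations, so its derivative is a scalar function times a constant matrix. Its Jacobian is constant, since $\gamma$ multiplies the $2$-form by a constant. So the lift is affine. By analytic continuation this affine map lifts $\gamma$ globally. It therefore normalizes the group of deck transformations of $\bC^2\to A/\{\pm1\}$, and descends to $A$.
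\end{proof}

\begin{proposition}[The full group is not Kummer]\label{prop:notkummer}
If $\Aut(X)$ is non-elementary and contains a parabolic element, then it is not a Kummer group.
\end{proposition}

\begin{proof}
Suppose it is. Then the limit set lies in $\NS_\bR(A)$, so $\NS(A)$ is isotropic of rank $3$ or $4$, and $\rho$ is $19$ or $20$. Moreover, every fibration $\pi$ with $M_\pi$ infinite comes from an elliptic fibration of $A$, so its singular fibers have type $I_0^*$. We construct one with fibers of another type.

The transcendental lattices satisfy $\cT_X\cong\cT_A(2)$ \cite[Prop.~4.3]{Mor}. So all squares in $\cT_X$ are divisible by $4$. Let $U$ be the hyperbolic plane, and put
\[
R=U\oplus\cT_X(-1)\ \text{ if }\rho=20,\qquad R=\cT_X(-1)\ \text{ if }\rho=19.
\]
The lattices $\NS(X)$ and $E_8(-1)^{\oplus2}\oplus R$ have the same signature and discriminant form. They are even and indefinite, and the discriminant group has at most three generators. So they are isomorphic \cite[Cor.~1.13.3]{Nik1}.

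Choose a primitive isotropic vector $e\in R$, in the summand $U$ if $\rho=20$. When $\rho=19$ such a vector exists by Witt cancellation, because $\NS(A)\oplus\cT_A$ is rationally $U^{\oplus3}$ and $\NS(A)$ is isotropic. In $\NS(X)$ we have
\[
e^\perp/e\cong E_8(-1)^{\oplus2}\oplus R',
\]
where $R'\neq0$ is negative definite with all squares divisible by $4$. So the roots of $e^\perp/e$ are exactly those of $E_8(-1)^{\oplus2}$. Up to sign and the Weyl group, $e$ is the class of an elliptic fibration $\pi$. It has two fibers of type $II^*$, and $M_\pi$ has rank $\rho-2-16>0$ by the Shioda--Tate formula \cite[\S3]{Nik2}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Aut(X)$ contains a loxodromic and a parabolic element, and acts discretely on $\bH$. So it is non-elementary, and Theorem~\ref{thm:dichotomy} and Proposition~\ref{prop:notkummer} apply. In case (i), $\Aut(X)$ acts as a lattice on $\bH$, with a cusp for each orbit of elliptic fibrations \cite[\S1.4.1, \S2.1]{FT1}. So the hypotheses hold. In case (ii) they hold by Nikulin's theorem \cite[Thm.~1]{Nik2}: if $\rho\ge6$ and $\Aut(X)$ is infinite, then some elliptic fibration has infinite automorphism group.
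\end{proof}

\section{Size of the set of rays with gaps}

\subsection*{Outline}
We prove Theorem~\ref{thm:full} in \S\ref{ssec:unbounded}. The point is that a gap bounds the automorphisms met along the geodesic, which twisting forbids after a long cusp excursion. The two parts of Theorem~\ref{thm:examples} are proved in \S\ref{ssec:fulldim} and \S\ref{ssec:small}.

\subsection{Unbounded geodesics}\label{ssec:unbounded}

\subsubsection{Setup}
Assume that $\rho\ge3$ and that $X$ has no $(-2)$-curves, so that every class in the positive cone of $\NS_\bR(X)$ is ample. Write the geodesic ray from $o$ to $f$ as $\xi_t=e^tf+e^{-t}f'$ for $t\ge0$, where $f'$ is nef and isotropic.

\begin{lemma}[A gap bounds the derivatives]\label{lem:L2}
Suppose that a closed positive current $\eta$ in the class $f$ vanishes on an open set $V$. For every open $V'\Subset V$ and $D>0$ there is $C$ such that
\[
\int_{V'}\|D\gamma\|^2\,d\!\Vol\le C
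\]
whenever $\gamma^*o$ is within distance $D$ of the ray.
\end{lemma}

\begin{proof}
Fix a closed positive current $\eta'$ in $f'$, and put $\lambda=2e^D$. Suppose that $d(o,\gamma_*\xi_t)\le D$. Then $\lambda\gamma_*\xi_t-o$ is in the positive cone, so it contains a K\"ahler form $\omega$. By \eqref{eq:green},
\[
\omega_0+\omega=\lambda\gamma_*(e^t\eta+e^{-t}\eta')+dd^cu,\qquad\|u\|_{L^1}\le C.
\]
Pulling back by $\gamma$ gives $\gamma^*\omega_0\le\lambda\eta'+dd^c(u\circ\gamma)$ on $V$. Pair this with $\chi\omega_0$, where $\chi\ge0$ is a fixed test function on $V$ equal to $1$ on $V'$. Since $\|u\circ\gamma\|_{L^1}=\|u\|_{L^1}$, we get $\int_{V'}\gamma^*\omega_0\wedge\omega_0\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Choose an invariant family of disjoint horoballs at the cusps, whose complement is cocompact and contains $o$. Since $f$ is irrational, the ray leaves each horoball that it enters. Since the ray is unbounded in the quotient, it makes arbitrarily long excursions into horoballs in the orbit of a single cusp, say that of $\pi$. The group $M_\pi$ acts cocompactly on the corresponding horosphere. So there are $D>0$, elements $\gamma_n\in\Aut(X)$ and distinct $g_n\in M_\pi$ such that the entry and exit points of these excursions are within $D$ of $\gamma_n^*o$ and $(g_n\gamma_n)^*o$.

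Suppose that $\eta_f$ vanishes on a nonempty open set. By Lemma~\ref{lem:L2} and Chebyshev's inequality, there are sets $Z_n$ of volume at least $c>0$ on which $\|D\gamma_n\|$ and $\|D(g_n\gamma_n)\|$ are at most $C$. Automorphisms preserve $\Vol$, so $\|(D\gamma_n)^{-1}\|$ is also bounded on $Z_n$. Therefore $\|Dg_n\|\le C$ on $\gamma_n(Z_n)$, which has volume at least $c$. This contradicts Lemma~\ref{lem:twist}(ii).

If $X$ is elliptic, the quotient is not compact. By ergodicity of the geodesic flow, almost every ray is then unbounded.
\end{proof}

\subsection{An example with full dimension}\label{ssec:fulldim}

\subsubsection{Setup}
We recall some facts from \cite[\S2.2]{FT2}. On a strict $(2,2,2)$-surface, the covering involutions $\sigma_x,\sigma_y,\sigma_z$ of the three projections to $(\bP^1)^2$ generate a group $\bZ/2*\bZ/2*\bZ/2$. It acts on the hyperbolic plane $\bH$ by the reflections in the sides of an ideal triangle. In the basis given by the three fiber classes, this action does not depend on the surface. Let $\Gamma_0$ be the kernel of the natural map to $(\bZ/2)^{3}$, and put
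\[
S_T:=\{\gamma\in\Gamma_0:|\gamma|\le T\}.
\]
The following bound is classical.

\begin{lemma}[Spectral bound]\label{lem:spectral}
For large $T$, the set $S_T$ satisfies conditions (a) and (b) of Theorem~\ref{thm:dimension} with $\kappa=T-2\log T-C$.
\end{lemma}

\begin{proof}
Condition (a) is the triangle inequality. For (b), use the upper half-plane with $o=i$, and put $\varphi(\gamma)=(\operatorname{Im}\gamma_*o)^{1/2}$. Comparing the sum with an integral,
\[
\sum_{s\in S_T}\varphi(\gamma s)\le C\varphi(\gamma)\int_{B(i,T+1)}y^{1/2}\,\frac{dx\,dy}{y^2}\le CTe^{T/2}\varphi(\gamma),
\]
because $|\log y|\le T+1$ and $|x|\le Ce^{T/2}y^{1/2}$ on this ball. By the Schur test, convolution by the indicator function of $S_T$ has norm at most $CTe^{T/2}$. Since $\Gamma_0$ is a lattice, $\#S_T\ge ce^T$ for large $T$ \cite{Pat}.
\end{proof}

\subsubsection{A family with a finite orbit}
Let $\cA\cong\bC^{18}$ be the affine space of equations
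\[
P=P_0(y,z)+xP_1(y,z)+x^2P_2(y,z),
\]
where $P_0,P_2$ lie in the span of $y^2,z^2,y^2z,yz^2,y^2z^2$, and $P_1$ has bidegree at most $(2,2)$ with $P_1(0,0)=1$. Each surface $X_P$ meets the line $\ell=\{y=z=0\}$ exactly at $p=(0,0,0)$ and $q=(\infty,0,0)$. It is smooth at both points, with local coordinates $(y,z)$.

\begin{proposition}[Strictness]\label{prop:strict}
For very general $P\in\cA$, the surface $X_P$ is smooth of Picard rank $3$.
\end{proposition}

\begin{proof}
We follow the usual monodromy argument; see \cite[Ch.~2--4]{Voi} for the tools. Put $Y=(\bP^1)^3$. Let $Y^\circ$ be the complement of $\ell$ and of the four lines $\{x\in\{0,\infty\},\ yz=0\}$ lying in $\{y=0\}$ or $\{z=0\}$ and parallel to the remaining axis. (That is, we remove $\{x=x_0,\,y=0\}$ and $\{x=x_0,\,z=0\}$ for $x_0=0,\infty$.)

The linear span of $\cA$ generates $1$-jets at each point of $Y^\circ$. Where $y,z\ne0$, use the sections $x^iy^2z^2$, $x^iyz^2$, $x^iy^2z$ with $0\le i\le2$. Where $z=0$, use $xy^2,xy,xy^2z,y^2$, and argue symmetrically where $y=0$. The same sections embed the torus $(\bC^*)^3$. So the pairs consisting of an equation and a singular point in $Y^\circ$ form an irreducible variety of dimension $17$.

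No member of $\cA$ is singular on $\ell$. A singularity at another point of $\{x=z=0\}$ forces the coefficients of $y^2$ and $y^2z$ in $P_0$ to vanish, and the other three lines are similar. Hence the locus $\Delta\subset\cA$ of singular surfaces has at most one component of codimension one. By projective biduality, the general member of that component has a single ordinary double point. Therefore the monodromy of $\cA\setminus\Delta$ on $H^2(X_P,\bQ)$ is generated by the reflections in a set of vanishing cycles which, up to sign, form a single orbit.

The total space $\cX\subset\cA\times Y$ is smooth. It is a bundle of affine spaces over $Y\setminus\ell$, and the rest, $\cA\times\{p,q\}$, has codimension two. So $H^2(\cX,\bQ)=H^2(Y,\bQ)$. By Deligne's global invariant cycle theorem, the monodromy invariants are exactly the span $N$ of the three fiber classes. So the vanishing cycles span $N^\perp$.

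For very general $P$, the subspace $\NS_\bQ(X_P)$ is monodromy invariant. Suppose it contains a nonzero class of $N^\perp$. This class is not orthogonal to all vanishing cycles. By the reflection formula, $\NS_\bQ(X_P)$ then contains one vanishing cycle, hence all of them. This gives $\rho=22$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(i)]
Let $X=X_P$ with $P\in\cA$ very general. The involution $\sigma_x$ exchanges $p$ and $q$, and is the identity in the coordinates $(y,z)$. Write $P=ay^2+by+c$ with $a,b,c$ polynomials in $x,z$. Then $\sigma_y$ sends $y$ to $-y-b/a$. We have $a(p)\ne0$ and $b=O(|x|+|z|^2)$, while $x=O(|y|^2+|z|^2)$ on $X$ near $p$. So $\sigma_y$ fixes $p$ with derivative $\operatorname{diag}(-1,1)$. In the same way $\sigma_z$ fixes $p$ with derivative $\operatorname{diag}(1,-1)$. By the symmetry $x\mapsto1/x$ of the family, the same holds at $q$.

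It follows that every element of $\Gamma_0$ fixes $p$ with derivative the identity. So for every $T$ and $\delta$, the set $S_T$ is $\delta$-slow on some neighborhood of $p$. By Theorem~\ref{thm:dimension} with $\alpha=1$ and Lemma~\ref{lem:spectral}, $\Gap(X)$ has dimension at least $1-O(T^{-1}\log T)$. Let $T\to\infty$.
\end{proof}

\subsection{An example with small supports}\label{ssec:small}

\subsubsection{Setup}
Following Moncet \cite{Mon} and \cite[\S2.4]{FT2}, we perturb a surface on which the three involutions commute. To control volumes we take this surface to be smooth. Let $X_0$ be defined by
\[
P^0=\sum_{i,j,k\in\{0,1\}}c_{ijk}\,x^{2i}y^{2j}z^{2k},
\]
where $c_{000}<0$ and the other coefficients are positive. These equations span a linear system without base points, so $X_0$ is smooth for general coefficients. Its real locus is a sphere contained in $\bR^3$.

Let $\Omega\subset\bC^3$ be the open set where the leading coefficients of $P^0$ in $x$, in $y$ and in $z$ are all nonzero. It contains $\bR^3$ and is invariant under sign changes of the coordinates. The set $X_0\setminus\Omega$ is a curve.

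\begin{proof}[Proof of Theorem~\ref{thm:examples}(ii)]
Choose a compact set $K\subset X_0\cap\Omega$, invariant under sign changes, with $X_0(\bR)\subset K$ and $\Vol(K)>1-\ve$. After rescaling $\bC^3$ we may assume that $K_1\Subset\Omega$. Let $\delta=\delta(K,1)$. Fix $T$ so large that $(\kappa-4)/T>1-\ve$, with $\kappa$ as in Lemma~\ref{lem:spectral}.

For an equation $P=ax^2+bx+c$, the formula $x\mapsto-x-b/a$ extends $\sigma_x$ to a birational involution of $\bC^3$. As $P\to P^0$, it converges to $x\mapsto-x$ uniformly on compact subsets of $\Omega$. The same holds for $\sigma_y$ and $\sigma_z$. Each of the finitely many elements of $S_T$ is a word in which every involution occurs an even number of times. Its extension therefore converges to the identity uniformly on $K_1$. So for all strict $X_P$ with $P$ near $P^0$, the set $S_T$ is $\delta$-slow on $X_P\cap K_1$.

Theorem~\ref{thm:dimension} gives a compact set of rays, of dimension greater than $1-\ve$, whose currents vanish on $W=X_P\cap K_{1/4}$. The surfaces $X_P$ form a smooth family near $X_0$, and their volume forms vary continuously. Hence for real $P$ near $P^0$ we have $\Vol(W)>1-\ve$ and $\emptyset\neq X_P(\bR)\subset W$. Strict surfaces are dense among these, since the others lie in countably many proper algebraic subsets of the parameter space.
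\end{proof}

\end{document}
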